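\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\hd}{\mathsf{h}}
\newcommand{\tl}{\mathsf{t}}
\newcommand{\st}{\mathsf{p}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
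\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nodal Algebras and Tame Orders]{Nodal Algebras and Tame Orders over Arbitrary Residue Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a module-finite algebra over a complete local noetherian ring, with no non-zero ideal of finite length, is tame if and only if it is nodal, and that it is wild otherwise. For every nodal algebra, we classify the indecomposable objects of the bounded derived category in terms of strings and bands. There is no restriction on the residue field, and the algebra need not contain a field. This extends a theorem of Drozd from algebraically closed fields to all coefficients. It settles the case, involving an inseparable extension in characteristic two, that Klingler and Levy left open in their classification of the tame commutative noetherian rings. It also shows that folded gentle algebras are derived tame, as Duffield expected, and places them in a class of gentle-like algebras that includes the species of type $B$.
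\end{abstract}
\maketitle
\tableofcontents

% =================================================
\section{Introduction}
% =================================================
Gentle and skewed-gentle algebras are unusual in that one can list their indecomposable complexes as well as their indecomposable modules (\cite{BM,BMM}). Burban and Drozd \cite{BDNodal,BDGentle} explained this by the fact that these algebras are \emph{nodal}. A nodal algebra has the same radical as a hereditary algebra, and differs from it by gluings of order two. Its complexes are therefore governed by a matrix problem of the kind solved by Nazarova and Roiter \cite{NR}, Bondarenko \cite{Bondarenko} and Crawley-Boevey \cite{CBClans}.

Over a field that is not algebraically closed, there are more ways to glue. The \emph{folded gentle algebras} of Duffield \cite{Duffield} have quadratic field extensions at some vertices, and generalise the species of types $C$ and $\wt C$. Duffield raises the question of gentle-like classes for all of the infinite Dynkin and Euclidean families. Duffield also expects that folded gentle algebras are derived tame, and that their indecomposable complexes can be classified. Their modules are covered by the work of Bennett-Tennenhaus and Crawley-Boevey on semilinear clannish algebras \cite{BTCB}. Other variants over non-closed fields appear in \cite{BBJW,BDReal,LiZhang}.

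For algebras of positive Krull dimension, one can ask for more, namely whether the nodal algebras are the \emph{only} tame ones. Drozd \cite{DrozdPure} proved that this is so for complete algebras over an algebraically closed field that have no minimal ideals. Klingler and Levy \cite{KL1,KL2,KL3} then treated commutative noetherian rings with arbitrary residue fields, where the nodal rings are called \emph{Dedekind-like}. Their classification has one gap. It does not decide the representation type of a Dedekind-like ring whose normalisation has an inseparable residue field extension. The basic example is
\begin{equation}\label{eq:Exceptional}
	K[[x,y]]/(y^2-ax^2), \qquad \operatorname{char} K=2,\quad a\in K\setminus K^2.
\end{equation}
To our knowledge, this case has remained open. It cannot be reached by unfolding or by extending scalars, since adjoining $\sqrt a$ produces a wild ring.

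In this paper, we solve both the classification problem and its converse with no assumption on the coefficients. Throughout, an \emph{algebra} is module-finite over a complete local noetherian ring. Tameness is meant in the sense of Crawley-Boevey \cite{CBGeneric}, which makes sense over any such ring. Our main result is the following.

\begin{thm*}[Theorem~\ref{thm:Main}]
Let $\Lambda$ be an algebra with no non-zero ideal of finite length. Then $\Lambda$ is tame if and only if it is nodal. If $\Lambda$ is not nodal, then it is wild.
\end{thm*}

Section~\ref{sec:Defn} contains the definitions and the main examples. In Section~\ref{sec:Bunches}, we introduce the matrix problems that we need, which we call \emph{bunches}. They are versions of the bundles of semichains of \cite{Bondarenko} and the clans of \cite{CBClans}. In place of a special loop, we allow any semisimple algebra of dimension two over a division ring. Following \cite{Duffield}, we call this a \emph{crease}. The special loops of \cite{BTCB} are the creases that are quotients of a skew polynomial ring twisted by an automorphism. The crease of the ring \eqref{eq:Exceptional} is not of this form.

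In Section~\ref{sec:Words}, we classify the representations of a bunch. As in \cite{NR,Bondarenko}, the idea is to reduce the problem to another of the same kind. The reduction that we use passes to an associated graded object and preserves the total dimension. It needs no presentation of the creases, so separability plays no role.

In Section~\ref{sec:Derived}, we pass from complexes to bunches by the method of Burban and Drozd \cite{BDNodal}, and obtain the following.

\begin{thm*}[Theorem~\ref{thm:Complexes}]
Let $\Lambda$ be a nodal algebra. The indecomposable objects of $K^b(\proj\Lambda)$ are in bijection with the pairs $(\Omega,U)$, where $\Omega$ is a string or a band and $U$ is an indecomposable finite-dimensional module over an explicit ring $\Lambda_\Omega$. For a string, $\Lambda_\Omega$ is semisimple. For a band, it is a skew Laurent polynomial ring or a free product of two creases, and $U$ is a regular representation of a Euclidean species.
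\end{thm*}

This also classifies the indecomposable objects of $\fmod\Lambda$ and $D^b(\fmod\Lambda)$ (Corollary~\ref{cor:Modules}). There are three kinds of crease, and they correspond to the ends of the Dynkin diagrams of types $B$, $C$ and $D$. Thus the finite-dimensional nodal algebras form a gentle-like class of the kind sought in \cite{Duffield}. The two problems described above are special cases.

\begin{cor*}[Corollaries~\ref{cor:Folded} and~\ref{cor:KL}]
Every folded gentle algebra is derived tame. Every complete Dedekind-like ring is tame, including the ring \eqref{eq:Exceptional}, and its indecomposable finitely generated modules are given by strings and bands.
\end{cor*}

In Section~\ref{sec:Wild}, we prove the converse. The proof uses no list of minimal wild rings. We consider projective modules with a flag on their generic fibre, and show that one indecomposable such object with three steps is enough to make the algebra wild. If there is no such object, then the irreducible lattices are so close to forming a chain that the algebra must be nodal. Appendix~\ref{sec:Example} works through the ring \eqref{eq:Exceptional}.

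% =================================================
\section{The Definition of Nodal Algebras}\label{sec:Defn}
% =================================================
\subsection{Preliminaries and notation}
We fix a complete local commutative noetherian ring $R$, with maximal ideal $\m$ and residue field $K$. An \emph{algebra} is an $R$-algebra that is finitely generated as an $R$-module. The case $R=K$ gives the finite-dimensional algebras. Every algebra is semiperfect, and is local if it has no non-trivial idempotents. Modules are right modules, and $R$ acts centrally on bimodules. We call a module \emph{local} if it has a simple top.

The \emph{endolength} of a module is its length over its endomorphism ring. A module is \emph{generic} if it is indecomposable, of infinite length and of finite endolength. Let $\FF$ be the free group on two generators.

\begin{defn}
An algebra $\Lambda$ is \emph{tame} if, for each $d$, there are only finitely many isomorphism classes of generic modules of endolength at most $d$ that are annihilated by a power of $\m$.

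It is \emph{wild} if there is an $R\FF$-$\Lambda$-bimodule $M$ with the following property. For all $R\FF$-modules $V$ and $V'$ that are free of finite rank over $R$, the module $V\otimes_{R\FF}M$ has finite length, and $V\otimes_{R\FF}M\cong V'\otimes_{R\FF}M$ implies $V/\m V\cong V'/\m V'$.
\end{defn}

For finite-dimensional algebras over an algebraically closed field, this notion of tameness is the usual one by \cite{CBGeneric}. Every finite-dimensional $K\FF$-module has the form $V/\m V$. So classifying the finite length modules over a wild algebra includes classifying pairs of invertible matrices over $K$ up to simultaneous similarity.

An additive functor is an \emph{epivalence} if it is full, dense and reflects isomorphisms. An epivalence induces a bijection on the isomorphism classes of indecomposable objects. It also induces surjections of endomorphism rings whose kernels lie in the radical.

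An algebra is \emph{serial} if the submodules of each indecomposable projective left or right module are totally ordered. We use the following known results.
\begin{enumerate}[label=(R\arabic*)]
	\item\label{R:Serial} Over a serial algebra, every finitely generated module is a direct sum of quotients of indecomposable projective modules \cite{Warfield}. If the algebra is artinian, then this holds for all modules \cite{EG}.
	\item\label{R:Endo} A module of finite endolength $d$ is a direct sum of copies of finitely many indecomposable modules, each of endolength at most $d$ \cite{CBEndo}.
	\item\label{R:Euclid} Over a finite-dimensional hereditary algebra of Euclidean type, the finite-dimensional indecomposable modules of defect zero are the regular ones, and they form a one-parameter family of tubes \cite{DR,RingelSpecies}. There is exactly one generic module \cite{RingelZiegler}.
	\item\label{R:Orders} Let $\mathcal D$ be a finite-dimensional division algebra over a complete discretely valued field. Its integral elements form a valuation ring $O$, which is finite over the valuation ring of the field. Let $U$ be a finite-dimensional left $\mathcal D$-space, and let $\mathcal C$ be a non-empty chain of full $O$-lattices in $U$ that is stable under $\mathcal D^\times$. Then the stabiliser $\Gamma$ of $\mathcal C$ in $\End_{\mathcal D}(U)$ is a hereditary serial order. The $\Gamma$-lattices in $U$ are the members of $\mathcal C$, every $\Gamma$-lattice is a direct sum of these, and $\rad\Gamma$ maps each member onto the next \cite[\S\S12, 13, 39]{Reiner}.
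\end{enumerate}

\subsection{Nodal pairs and nodal algebras}
\begin{defn}
A \emph{nodal pair} is an inclusion of algebras $\Lambda\subseteq\Gamma$ such that
\begin{enumerate}[label=(N\arabic*)]
	\item $\Gamma$ is serial;
	\item $\rad\Lambda=\rad\Gamma$; and
	\item\label{N3} the $\Gamma$-module $S\otimes_\Lambda\Gamma$ has length at most $2$ for every simple $\Gamma$-module $S$.
\end{enumerate}
An algebra $\Lambda$ is \emph{nodal} if it belongs to a nodal pair in which $\Gamma$ is hereditary.
\end{defn}

We write $J$ for the common radical, and put $\ol\Lambda=\Lambda/J$ and $\ol\Gamma=\Gamma/J$. Note that $\Lambda/J^d\subseteq\Gamma/J^d$ is a nodal pair for each $d\geq1$.

\begin{rem}
In \cite{DrozdPure,BDNodal}, one asks instead that $T\otimes_\Lambda\Gamma$ has $\Lambda$-length at most $2$ for every simple $\Lambda$-module $T$. This is equivalent to \ref{N3}. Indeed, both conditions say that whenever $T$ is a summand of $S$, the $\Gamma$-length of $T\otimes_\Lambda\Gamma$ and the $\Lambda$-length of $S$ have product at most $2$.
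\end{rem}

\begin{exam}\label{ex:Dedekind}
A complete local commutative ring $\Lambda$ is \emph{Dedekind-like} if it is reduced and one-dimensional, its maximal ideal is the radical of its normalisation $\Gamma$, and $\Gamma$ is generated by two elements as a $\Lambda$-module \cite{KL1}. Such a ring is nodal, with $R=\Lambda$. The ring $\ol\Gamma$ is $K$, or $K\times K$, or a quadratic field extension of $K$.
\end{exam}

\begin{exam}\label{ex:TypeB}
Let $E/K$ be a quadratic field extension, and let $\Gamma$ be the algebra of upper triangular $n\times n$ matrices over $E$. The matrices whose first diagonal entry lies in $K$ form a nodal subalgebra. It is the hereditary algebra of a species of type $B_n$.
\end{exam}

\begin{exam}\label{ex:Folded}
A folded gentle algebra $\Lambda$, as defined in \cite{Duffield}, is given by a quiver with ordinary arrows and crease loops. A crease loop $\eta$ at a vertex $v$ generates a quadratic field extension $E_v$ of $K$. Such a vertex has at most one incoming ordinary arrow $\alpha$ and at most one outgoing ordinary arrow $\beta$, and $\alpha\beta=0$. At all other vertices, the usual gentle conditions hold. We claim that $\Lambda$ is nodal.

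A \emph{thread} is a maximal path of ordinary arrows that has no zero relation at an ordinary vertex. An isolated vertex also counts as a thread. Altogether, the threads visit each ordinary vertex at most twice and each crease vertex once. For a thread with vertices $v_0,\ldots,v_n$, put $W_j=K$ if $v_j$ is ordinary and $W_j=E_{v_j}$ otherwise. Consider the algebra of block upper triangular $K$-linear endomorphisms of $W_0\oplus\cdots\oplus W_n$, and let $\Gamma$ be the product of these algebras over all threads. Then $\Gamma$ is hereditary and serial.

Let the vertices act by projections and the crease loops by multiplication. Let the $j$-th arrow of a thread act by the map $W_{j-1}\to W_j$ given by $w\mapsto\tau(w)1$, where $\tau$ is the identity on $K$ and $\tau(a+b\eta)=b$ on $E_v$. The relations of $\Lambda$ hold, and the path basis of $\rad\Lambda$ maps to a basis of $\rad\Gamma$. So $\Lambda\subseteq\Gamma$, and the radicals agree. The inclusion $\ol\Lambda\subseteq\ol\Gamma$ is a product of inclusions $K\subseteq K$, $K\subseteq K\times K$ and $E_v\subseteq\End_K(E_v)$, each of which satisfies \ref{N3}.
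\end{exam}

% =================================================
\section{Bunches and Their Refinements}\label{sec:Bunches}
% =================================================
In this section and the next, all division rings are finite-dimensional $K$-algebras. Vector spaces over them may have any dimension.

\subsection{Gluings and bunches}
\begin{defn}
Let $(D_i)_{i\in I}$ be a family of division rings. A \emph{gluing} on $I$ is an involution $i\mapsto i^*$, together with data of one of the following kinds for each orbit.
\begin{enumerate}[label=(G\arabic*)]
	\item A \emph{tie}: here $i^*\neq i$, and we are given a $D_i$-$D_{i^*}$-bimodule $\Theta_i$ that is one-dimensional on both sides. We write $\Theta_{i^*}$ for its inverse.
	\item A \emph{crease}: here $i^*=i$, and we are given a semisimple $K$-algebra $\Sigma_i\supset D_i$ of dimension two over $D_i$. We put $\Theta_i=\Sigma_i/D_i$.
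	\item A \emph{free} index: here $i^*=i$, and there are no data.
\end{enumerate}
A \emph{module} over the gluing is a family of $D_i$-spaces $V_i$, almost all zero, with an isomorphism $V_i\otimes\Theta_i\cong V_{i^*}$ for each tie and an extension of the action on $V_i$ to $\Sigma_i$ for each crease.
\end{defn}

A crease has length at most two as a module over itself. So it is $D_i\times D_i$, or a division ring, or an algebra of $2\times2$ matrices over a division ring. We do not assume that $\Sigma_i\to\Theta_i$ splits as a map of bimodules.

\begin{defn}
A \emph{bunch} $\B$ consists of a map $\varphi\colon I_1\to I_0$ with totally ordered fibres, division rings $(D_i)_{i\in I_0}$, a gluing on $I_0$ and a gluing on $I_1$, where $D_a=D_{\varphi(a)}$ for $a\in I_1$. A \emph{representation} of $\B$ consists of
\begin{enumerate}[label=(\alph*)]
	\item a module $V$ over the gluing on $I_0$;
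	\item on each $V_i$, a filtration of the form $F_aV_i=\bigoplus_{c\leq a}V^{(c)}$, where $a,c\in\varphi^{-1}(i)$ and $V_i=\bigoplus_cV^{(c)}$ is some decomposition with finitely many non-zero summands; and
	\item a module structure over the gluing on $I_1$ on the spaces $\gr_aV=F_aV_{\varphi(a)}/F_{<a}V_{\varphi(a)}$.
\end{enumerate}
A morphism is a map of modules $f$ that preserves the filtrations and is such that $\gr f$ is a map of modules. We call $a$ a \emph{jump} of $V$ if $\gr_aV\neq0$. The \emph{endolength} of $V$ is the length of $\bigoplus_iV_i$ over $\End(V)$.
\end{defn}

\subsection{Filtered modules over a tie or a crease}
Fix a tie or a crease $\{i,i^*\}$ in $I_0$. We treat the two cases together. For a crease, put $\Delta=D_i$ and $\Sigma=\Sigma_i$. For a tie, put
\[
	\Delta=D_i\times D_{i^*}\subset\Sigma=\begin{pmatrix}D_i&\Theta_i\\ \Theta_{i^*}&D_{i^*}\end{pmatrix},
\]
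and order $\varphi^{-1}\{i,i^*\}$ by placing the fibre of $i$ before that of $i^*$. Let $\eps$ be the identity of $D_i$. In both cases $\Sigma$ is semisimple and $\eps\Sigma/D_i=\Theta_i$. The data (a) and (b) over $\{i,i^*\}$ amount to a $\Sigma$-module filtered by $\Delta$-submodules, in which $\gr_a$ is a $D_a$-space. We call this a \emph{filtered module}.

The following filtered modules are called \emph{standard}.
\begin{itemize}
	\item For $a<b$ with $\varphi(a)=i$ and $\varphi(b)=i^*$, the module $X_{ab}=\eps\Sigma$, where $F_c$ is $0$ for $c<a$, is $D_i$ for $a\leq c<b$, and is $\eps\Sigma$ for $c\geq b$. Thus $\gr_aX_{ab}=D_i$ and $\gr_bX_{ab}=\Theta_i$.
	\item For a crease and a simple $\Sigma$-module $S$, the module $X_{a,S}=S$ with its only jump at $a$.
\end{itemize}

\begin{lem}\label{lem:Frobenius}
For every $D_i$-space $U$ and $\Sigma$-module $V$, the projection $\eps\Sigma\to\Theta_i$ induces a bijection
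\[
	\Hom_\Sigma(V,U\otimes\eps\Sigma)\to\Hom_\Delta(V,U\otimes\Theta_i).
\]
\end{lem}
\begin{proof}
By adjunction, we must show that the $\Sigma$-linear map $U\otimes\eps\Sigma\to\Hom_\Delta(\Sigma,U\otimes\Theta_i)$ is bijective. Both sides commute with direct sums, so we may take $U=D_i$. The kernel is then a $\Sigma$-submodule contained in $D_i$. It is zero, since every non-zero element of $D_i$ generates $\eps\Sigma$. Both sides have dimension $2\dim_KD_i$ over $K$.
\end{proof}

\begin{lem}\label{lem:Standard}
Every filtered module is a direct sum of standard ones.
\end{lem}
\begin{proof}
We use induction on the number of jumps. Let $a$ be the first jump of $V$ and put $U=F_aV$. Then $\varphi(a)=i$. The largest $\Sigma$-submodule of $U$ has a $\Sigma$-complement in $V$, and it lies in every non-zero term of the filtration. It therefore splits off as a sum of modules $X_{a,S}$. So we may assume that $U$ contains no non-zero $\Sigma$-submodule.

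Choose $\theta\in\eps\Sigma$ whose image is a basis of $\Theta_i$. Suppose that $u+u'\theta=0$ with $u,u'\in U$. Then $u'\Sigma\subseteq U$, so $u'=0$. Hence $U\Sigma=U\otimes\eps\Sigma$ and $U\Sigma/U=U\otimes\Theta_i$. The filtration that $V$ induces on $U\otimes\Theta_i$ comes from a finite filtration of $U$, because $\Theta_i$ is invertible. Splitting the latter shows that $U\Sigma$, with its induced filtration, is a direct sum of modules $X_{ab}$.

Finite filtrations of vector spaces split, so there is a filtered $\Delta$-linear retraction $V/U\to U\Sigma/U$. By Lemma~\ref{lem:Frobenius}, it lifts uniquely to a $\Sigma$-linear map $V\to U\Sigma$. By uniqueness, the lift is the identity on $U\Sigma$. It is filtered, since $U$ lies in every non-zero term of the filtration. Thus $U\Sigma$ is a direct summand of $V$, and its complement has fewer jumps.
\end{proof}

We now give each non-zero graded piece of a standard module a \emph{label}. The piece $\gr_aX_{ab}$ has label $b$, the piece $\gr_bX_{ab}$ has label $a$, and the piece $\gr_aX_{a,S}$ has label $a$.

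\begin{lem}\label{lem:Labels}
Let $X$ and $Y$ be standard. A family of linear maps $f_c\colon\gr_cX\to\gr_cY$ is induced by a filtered $\Sigma$-linear map if and only if the following hold.
\begin{enumerate}[label=(\alph*)]
	\item $f_c=0$ whenever the label of $\gr_cY$ is larger than that of $\gr_cX$.
	\item If $X=Y=X_{ab}$, then $f_b=f_a\otimes\Theta_i$.
	\item If $X=X_{a,S}$ and $Y=X_{a,S'}$, then $f_a$ is $\Sigma$-linear.
\end{enumerate}
\end{lem}
\begin{proof}
A morphism $X_{ab}\to Y$ is the same as an element $y\in(F_aY)\eps$ with $y\Sigma\subseteq F_bY$. First let $Y=X_{a'b'}$.
\begin{itemize}
	\item If $b'\leq a$, then $y$ is arbitrary. A common jump exists only when $b'=a$. In that case $f_a$ is arbitrary, and the label drops from $b$ to $a'$.
	\item If $a'\leq a<b'\leq b$, then $y$ is any element of $D_i$. It induces multiplication by $y$ on $\gr_a$ if $a'=a$, and on $\gr_b$ if $b'=b$. If only one of these equalities holds, then the corresponding label drops. If both hold, then we obtain (b).
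	\item In the remaining cases, $a<a'$ or $b<b'$, and $y=0$. At any common jump, the label rises.
\end{itemize}
Next let $Y=X_{c,S}$. Then $y$ is arbitrary if $c\leq a$, and is zero otherwise. So $f_a$ is arbitrary when $c=a$ and $f_b=0$ when $c=b$, in agreement with (a).

A morphism $X_{c,S}\to X_{a'b'}$ is any $\Sigma$-linear map if $b'\leq c$. It is zero otherwise, since $D_i$ contains no non-zero $\Sigma$-submodule. When $c=b'$, Lemma~\ref{lem:Frobenius} shows that $f_c$ is arbitrary, and here the label drops. When $c=a'$, the label rises. Finally, (c) is clear.
\end{proof}

\subsection{The refinement of a bunch}
\begin{defn}
Let $\B$ be a bunch, and put
\[
	I_2=\{(a,b)\in I_1\times I_1:\varphi(b)=\varphi(a)^*,\text{ and }a=b\text{ if }\varphi(a)\text{ is free}\}.
\]
Map $I_2$ to $I_1$ by $(a,b)\mapsto a$, and order the fibres by $b$. Define a gluing on $I_2$ by $(a,b)^*=(b,a)$, with the following data. If $a<b$, then $(a,b)$ is a tie with bimodule $\Theta_{\varphi(a)}$. The index $(a,a)$ is a crease with algebra $\Sigma_{\varphi(a)}$ if $\varphi(a)$ is a crease, and is free if $\varphi(a)$ is free. The \emph{refinement} $\B'$ of $\B$ is the bunch $I_2\to I_1$, with this gluing on $I_2$ and the given gluing on $I_1$.
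\end{defn}

\begin{prop}\label{prop:Refine}
There is an epivalence $V\mapsto V'$ from the representations of $\B$ to those of $\B'$ such that $V'_a=\gr_aV$ and $f'=\gr f$.
\end{prop}
\begin{proof}
The family $\gr V$ is a module over the gluing on $I_1$. Over each tie or crease of $I_0$, decompose $V$ as in Lemma~\ref{lem:Standard}, and filter $\gr_aV$ by labels. Over a free index, give $\gr_aV$ its only possible filtration. The summands $X_{ab}$ tie the new graded piece at $(a,b)$ to the one at $(b,a)$. The summands $X_{a,S}$ make the piece at $(a,a)$ a $\Sigma$-module. This defines $V'$. By Lemma~\ref{lem:Labels}, $\gr f$ respects these structures for every morphism $f$. So we have a functor.

Consider a morphism $V'\to W'$. Its blocks between standard summands satisfy the conditions of Lemma~\ref{lem:Labels}, so each block lifts. Lifting the zero blocks by zero, we obtain a filtered map $f\colon V\to W$ of modules over $I_0$. It is a morphism of representations, since $\gr f$ is the given map of modules over $I_1$. Thus the functor is full.

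Given a representation of $\B'$, split its filtrations and decompose its graded pieces into one-dimensional tied pairs and simple modules over creases. Take the corresponding direct sum of standard modules. Over free indices, take the direct sum of the given spaces. We obtain a filtered module $V$ such that $\gr V$ is identified with the given family of spaces, and we transport the module structure over $I_1$ to $\gr V$. So the functor is dense. It reflects isomorphisms because the filtrations are finite.
\end{proof}

% =================================================
\section{Words, Strings and Bands}\label{sec:Words}
% =================================================
\subsection{Words}
Let $\B$ be a bunch. We call the elements of $I_1$ \emph{letters}.

\begin{defn}
A \emph{word} is a map $w\colon\mathbb Z\to I_1$ with the following properties.
\begin{enumerate}[label=(W\arabic*)]
	\item If $j$ is even, then $w(j+1)=w(j)^*$. If $j$ is odd, then $\varphi(w(j+1))=\varphi(w(j))^*$.
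	\item Suppose that $j$ is even and $w(j)$ is free, or that $j$ is odd and $\varphi(w(j))$ is free. Then $w(j-m)=w(j+1+m)$ for all $m$.
\end{enumerate}
We define two involutions on the set of words by $(r_0w)(j)=w(-1-j)$ and $(r_1w)(j)=w(1-j)$. An \emph{orbit} is an orbit of the group that they generate.
\end{defn}

An orbit is finite precisely when its words are periodic. Iterating the refinement gives a sequence of bunches $\B_n=(I_{n+1}\to I_n)$, with $\B_0=\B$. We write $r_n$ for $r_0$ or $r_1$ according to the parity of $n$.

\begin{lem}\label{lem:Limit}
The set of words is in bijection with $\varprojlim I_n$, by a map $w\mapsto(w_n)_{n\geq0}$ such that $w_1=w(0)$ and $(r_nw)_n=(w_n)^*$.
\end{lem}
\begin{proof}
Put $w_0=\varphi(w(0))$ and $w_1=w(0)$, and define recursively
\begin{equation}\label{eq:Recursion}
	w_{n+2}=\bigl(w_{n+1},(r_nw)_{n+1}\bigr).
\end{equation}
By induction, (W1) gives $(r_nw)_n=(w_n)^*$. An index of $I_{n+2}$ is free exactly when its image in $I_n$ is free, so (W2) shows that $w_{n+2}\in I_{n+2}$.

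Conversely, the map $I_{n+2}\to I_n$ commutes with the involutions. So the even and the odd involutions induce involutions $r_0$ and $r_1$ of $\varprojlim I_n$, and these satisfy \eqref{eq:Recursion}. Given an element of the limit, apply the alternating products of $r_0$ and $r_1$ to it and record the components in $I_1$. This gives a word, and by \eqref{eq:Recursion} the two constructions are mutually inverse.
\end{proof}

Give a word $w$ the division ring $D_w=D_{w(0)}$, and follow the gluing data at $w_0,w_2,w_4,\ldots$. A free index stays free, and a tie remains the same tie. A crease remains the same crease if $r_0w=w$, and otherwise it eventually becomes a tie. So the data stabilise, and define a gluing on the set of words with involution $r_0$. In the same way, the odd terms define a gluing with involution $r_1$.

\begin{defn}
Let $\Omega$ be a finite orbit. An \emph{$\Omega$-module} is a family of $D_w$-spaces $(U_w)_{w\in\Omega}$ with a module structure over each of these two gluings.
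\end{defn}

\subsection{Strings and bands}
Join each $w\in\Omega$ to $r_0w$ and $r_1w$. The resulting graph is a cycle, or a segment with a fixed point of an involution at each end. All of its edges are ties, and we use them to transport the structure to a single division ring $D$. It follows that the $\Omega$-modules are the modules over a ring $\Lambda_\Omega$ of one of three kinds.
\begin{enumerate}[label=(\alph*)]
	\item $\Omega$ is a \emph{string} if it is a segment with a free end. Then $\Lambda_\Omega$ is $D$ if the other end is free, and is the crease at the other end if not. There are one or two indecomposable modules, each of dimension at most two over $D$.
	\item $\Omega$ is an \emph{asymmetric band} if it is a cycle. Then $\Lambda_\Omega=D[T,T^{-1};\sigma]$, where the automorphism $\sigma$ describes the tensor product of the ties around the cycle.
	\item $\Omega$ is a \emph{symmetric band} if it is a segment whose ends are creases $\Sigma$ and $\Sigma'$. Then $\Lambda_\Omega$ is the free product $\Sigma\ast_D\Sigma'$.
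\end{enumerate}

\begin{lem}\label{lem:Bands}
Let $\Omega$ be a band. The $\Omega$-modules form a full subcategory of the modules over a hereditary algebra $H$ of Euclidean type, defined by the invertibility of two structure maps. The finite-dimensional $\Omega$-modules are regular, and there is at most one generic $\Omega$-module.
\end{lem}
\begin{proof}
In case (b), let $H$ be the algebra of the bimodule $D\oplus D_\sigma$. The $\Omega$-modules are the pairs of invertible maps, and they have defect zero.

In case (c), let $H$ be the algebra whose modules consist of a $D$-space $U_0$, a $\Sigma$-module $U_1$, a $\Sigma'$-module $U_2$ and $D$-linear maps $U_1\leftarrow U_0\to U_2$. The $\Omega$-modules are those in which both maps are invertible. The valued graph of $H$ is a star with centre $D$. Each crease contributes two simple edges, or one edge of valuation $(1,2)$ or $(2,1)$. So the graph is Euclidean. Let $Z$ be an $\Omega$-module that is free of rank one over both $\Sigma$ and $\Sigma'$. For every finite-dimensional $\Omega$-module $U$, the Euler form is $\langle Z,U\rangle=(2+1+1-2-2)\dim_KU_0=0$. Taking $U=Z$ shows that the class of $Z$ is isotropic, so every $U$ has defect zero.

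In both cases the subcategory is closed under direct summands, so \ref{R:Euclid} applies.
\end{proof}

\begin{thm}\label{thm:Bunch}
Let $\B$ be a bunch. The isomorphism classes of indecomposable representations $V$ of finite endolength are in bijection with the pairs $(\Omega,U)$, where $\Omega$ is a string or a band and $U$ is an isomorphism class of indecomposable $\Omega$-modules of finite endolength. Under this bijection,
\[
	\gr_aV\cong\bigoplus_{w\in\Omega,\ w(0)=a}U_w,
\]
and $|\Omega|$ is at most the endolength of $V$.
\end{thm}
\begin{proof}
Let $\Omega$ be a finite orbit, and take $n$ so large that $\Omega$ maps injectively to $I_n$. The gluings on the images of $\Omega$ in $I_n$ and $I_{n+1}$ are then the limiting ones. So an $\Omega$-module is the same as a representation of $\B_n$ whose jumps lie in the image of $\Omega$. All of its filtrations are trivial, and its refinement is the same $\Omega$-module, viewed as a representation of $\B_{n+1}$. By Proposition~\ref{prop:Refine}, an indecomposable $\Omega$-module $U$ is the $n$-th refinement of an indecomposable representation $V$ of $\B$. This $V$ is unique up to isomorphism and does not depend on $n$. Distinct pairs $(\Omega,U)$ give non-isomorphic representations, because distinct finite orbits have disjoint images in $I_n$ for large $n$.

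Now let $V$ be any indecomposable representation, and let $V^{(n)}$ be its $n$-th refinement. The total space of $V^{(n)}$ is obtained from that of $V$ by repeatedly taking associated graded modules over $\End(V)$. Since $\End(V)\to\End(V^{(n)})$ is surjective, $V$ and $V^{(n)}$ have the same endolength $d$. Suppose that $d$ is finite. Then $V^{(n)}$ has at most $d$ non-zero components. Their number does not decrease with $n$, so it is eventually constant. From then on, each non-zero component has exactly one jump, and the supports of the $V^{(n)}$ map bijectively onto each other. Their inverse limit is a set $\Omega$ of at most $d$ words, which is stable under $r_0$ and $r_1$. It is a single orbit because $V^{(n)}$ is indecomposable. Thus $V^{(n)}$ is an $\Omega$-module for large $n$. The formula for $\gr_aV$ follows from the construction.
\end{proof}

% =================================================
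\section{The Derived Category of a Nodal Algebra}\label{sec:Derived}
% =================================================
Let $\Lambda\subseteq\Gamma$ be a nodal pair. A complex of projective modules $X$ is \emph{minimal} if its differential has image in $XJ$. We consider minimal complexes and chain maps in the following two settings.
\begin{enumerate}[label=(C\arabic*)]
	\item\label{C1} $\Gamma$ is hereditary, and the complexes are bounded and have finitely generated terms.
	\item\label{C2} $\Gamma$ is artinian, and the complexes lie in degrees $-1$ and $0$ and have arbitrary projective terms.
\end{enumerate}

\subsection{The bunch of a nodal pair}
Choose orthogonal idempotents $\eps_i\in\Gamma$ such that the modules $P_i=\eps_i\Gamma$ represent the indecomposable projectives, and let $\eps$ be their sum. Put $D_i=\eps_i\ol\Gamma\eps_i$ and $\Delta=\prod_iD_i=\eps\ol\Gamma\eps$. The bimodule $T=\ol\Gamma\eps$ is faithful over the semisimple algebra $\ol\Lambda$. Let $\Sigma\supseteq\Delta$ be its algebra of $\ol\Lambda$-endomorphisms, acting on the right. Then $-\otimes_{\ol\Lambda}T$ is an equivalence from $\ol\Lambda$-modules to $\Sigma$-modules.

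\begin{lem}
The inclusion $\Delta\subseteq\Sigma$ is a product of ties, creases and free indices.
\end{lem}
\begin{proof}
Semisimple $K$-algebras are symmetric. So the $\ol\Lambda$-dual of $T\eps_i$ is its $K$-dual, which is the simple $\Gamma$-module $S_i=P_i/P_iJ$. Hence $\eps_i\Sigma=\Hom_{\ol\Lambda}(T\eps_i,T)\cong S_i\otimes_{\ol\Lambda}T$, and this has length at most two over $\Delta$ by \ref{N3}.

Since $\Sigma$ is semisimple, $\eps_i\Sigma\eps_j\neq0$ implies $\eps_j\Sigma\eps_i\neq0$. If this happens for some $j\neq i$, then $\eps_i+\eps_j$ is central. The corresponding block has diagonal corners $D_i$ and $D_j$, so it is a tie. Otherwise $\eps_i$ is central, and $\eps_i\Sigma$ is $D_i$ or a crease.
\end{proof}

Let $I_0$ be the set of pairs $(n,i)$, where $n$ is a degree. We use the gluing $\Sigma$ in each degree.

An \emph{elementary complex} over $\Gamma$ is a shift of some $P_i$, which we call a \emph{stalk}, or a shift of the minimal presentation $P_j\to P_i$ of $P_i/P_iJ^l$, where $l\geq1$ and $P_iJ^l\neq0$. The latter has two \emph{ends}: its \emph{head} $\hd_l$ at $P_i$ and its \emph{tail} $\tl_l$ at $P_j$. A stalk has one end $\st$. Let $I_1$ be the set of ends of the elementary complexes that lie in the allowed degrees. We map an end at $P_i$ in degree $n$ to $(n,i)$. As $\Gamma$ is serial, each fibre contains at most one head and one tail for each $l$. We order the fibre by
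\begin{equation}\label{eq:Order}
	\hd_1<\hd_2<\cdots<\st<\cdots<\tl_2<\tl_1.
\end{equation}
The end of a stalk is free. The head and the tail of an elementary complex are tied by the bimodule $\eps_i(J^l/J^{l+1})\eps_j$. This defines a bunch $\B(\Lambda)$.

\begin{prop}\label{prop:Complexes}
There is an epivalence from the minimal complexes over $\Lambda$ to the representations of $\B(\Lambda)$, which sends $X$ to $(X/XJ)\otimes_{\ol\Lambda}T$. In setting \ref{C1} we take finite-dimensional representations, and in setting \ref{C2} we take all representations.
\end{prop}
\begin{proof}
We first consider a minimal complex $Y$ over $\Gamma$. By \ref{R:Serial}, it is a direct sum of elementary complexes. In setting \ref{C1} this holds because a complex over a hereditary ring is determined by its cohomology. In setting \ref{C2}, $Y$ is the sum of a minimal presentation and a stalk in degree $-1$.

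Let $a$ and $b$ be ends in the same fibre, and consider the chain maps from the elementary complex of $a$ to that of $b$. We determine the maps that they induce on the top of the common term $P_i$. An automorphism of $P_i$ maps $P_iJ^l$ into $P_iJ^{l'}$ exactly when $l\geq l'$. So it extends to a chain map from $\hd_l$ to $\hd_{l'}$ exactly when $l\geq l'$, where a stalk counts as $\hd_\infty$. Dually, it extends from $\tl_l$ to $\tl_{l'}$ exactly when $l\leq l'$, where a stalk counts as $\tl_\infty$. It always extends by zero from a tail to a head, and it never extends from a head to a tail.

Thus the induced map is zero if $a<b$. If $a>b$, then it is arbitrary, and the extension can be chosen to vanish on the top of the other term. If $a=b$, then it is arbitrary, and it determines the map on the other end through the tie. Filter $(Y/YJ)\eps$ by the ends of the summands of $Y$. We conclude that this gives an epivalence from the minimal complexes over $\Gamma$ to the filtered $\Delta$-modules with ties. These are the representations of $\B(\Lambda)$ with the action of $\Sigma$ omitted.

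Now let $X$ be a minimal complex over $\Lambda$, and put $Y=X\otimes_\Lambda\Gamma$. Then $XJ=YJ$, so $X$ is the preimage in $Y$ of $\ol X=X/XJ$, and $\ol X\otimes_{\ol\Lambda}\ol\Gamma=Y/YJ$. Hence the chain maps $X\to X'$ are the chain maps $Y\to Y'$ that take $\ol X$ into $\ol{X'}$.

Conversely, let $Y$ be minimal, and let $\ol X\subseteq Y/YJ$ be a graded $\ol\Lambda$-submodule with $\ol X\otimes_{\ol\Lambda}\ol\Gamma=Y/YJ$. Its preimage $X$ in $Y$ is a subcomplex, since $Y$ is minimal. Lift a projective cover $P\to\ol X$ over $\Lambda$ to a map $P\to Y$. Then $P\otimes_\Lambda\Gamma\to Y$ is an isomorphism on tops, and hence is an isomorphism of graded modules. It identifies $P$ with $X$. So $X$ is a minimal complex of projective $\Lambda$-modules.

By Morita equivalence, the choice of $\ol X$ is the same as the choice of a $\Sigma$-module structure on $(Y/YJ)\eps$ that extends the action of $\Delta$. Adding this structure to both sides of the first epivalence gives the result.
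\end{proof}

\subsection{Classification of indecomposable complexes and modules}
\begin{thm}\label{thm:Complexes}
Let $\Lambda$ be a nodal algebra. The isomorphism classes of indecomposable objects of $K^b(\proj\Lambda)$ are in bijection with the pairs $(\Omega,U)$, where $\Omega$ is a string or a band of $\B(\Lambda)$ and $U$ is an isomorphism class of indecomposable finite-dimensional $\Lambda_\Omega$-modules.

If $X$ is the minimal complex of $(\Omega,U)$, then the elementary complex with end $a$ has multiplicity $\sum_{w(0)=a}\dim_{D_w}U_w$ in $X\otimes_\Lambda\Gamma$.
\end{thm}
\begin{proof}
Every object is homotopy equivalent to a minimal complex, and a homotopy equivalence of minimal complexes is an isomorphism. Now apply Proposition~\ref{prop:Complexes} and Theorem~\ref{thm:Bunch}.
\end{proof}

\begin{cor}\label{cor:Modules}
Let $\Lambda$ be a nodal algebra and let $n$ be an integer. The indecomposable objects of $D^b(\fmod\Lambda)$ with cohomology in degrees greater than $-n$ correspond to the pairs $(\Omega,U)$ whose letters lie in degrees at least $-n$ and do not all lie in degree $-n$. The indecomposable finitely generated modules correspond to the pairs whose letters lie in degrees $-1$ and $0$ and do not all lie in degree $-1$.
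\end{cor}
\begin{proof}
Take a minimal projective resolution and delete its terms in degrees less than $-n$. Chain maps of the truncations extend, and the deleted part is the minimal resolution of the kernel of the differential in degree $-n$. So truncation is an epivalence onto the minimal complexes in degrees at least $-n$ that have no stalk summand in degree $-n$. For modules, use minimal presentations in the same way.
\end{proof}

\begin{thm}\label{thm:Tame}
Every nodal algebra is tame.
\end{thm}
\begin{proof}
Let $G$ be a generic module of endolength at most $d$ that is annihilated by a power of $\m$. The submodules $GJ^j$ are stable under $\End(G)$, so $GJ^d=0$. We work with the nodal pair $\Lambda/J^d\subseteq\Gamma/J^d$ in setting \ref{C2}. Its bunch has finitely many letters.

The minimal presentation $X$ of $G$ is indecomposable, and $\End(X)\to\End(G)$ is surjective. The tops of the two terms of $X$ are $G/GJ$ and $\Tor_1(G,\ol\Lambda)$. The latter is a subquotient of $G^r$ over $\End(G)$, where $r$ is the number of generators of $J$ as a left ideal. So the representation of $X$ has endolength at most $cd$, for a constant $c$ that depends only on the pair $\Lambda\subseteq\Gamma$.

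By Theorem~\ref{thm:Bunch}, $G$ is determined by a pair $(\Omega,U)$ with $|\Omega|\leq cd$ and with $U$ generic. There are finitely many such $\Omega$, since their words have bounded period. A string has no generic module, and a band has at most one by Lemma~\ref{lem:Bands}.
\end{proof}

\begin{cor}\label{cor:Folded}
Every finite-dimensional nodal algebra, and in particular every folded gentle algebra, is derived tame in the following sense. The indecomposable minimal complexes that lie in a given finite range of degrees and have dimension at most $d$ come from finitely many strings and finitely many bands.
\end{cor}
\begin{proof}
Only finitely many letters lie in the given degrees, and $|\Omega|$ is bounded in terms of $d$. Folded gentle algebras are nodal by Example~\ref{ex:Folded}.
\end{proof}

For a folded gentle algebra, the creases of $\B(\Lambda)$ are the fields $E_v$. So the ring of a symmetric band is $K\langle x,y\rangle/\langle p(x),q(y)\rangle$ for irreducible quadratic polynomials $p$ and $q$, as it is for modules in \cite{Duffield}. The algebras of Example~\ref{ex:TypeB} have the crease $\End_K(E)\supset E$, and the creases $K\times K$ give the special loops of skewed-gentle algebras.

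\begin{cor}\label{cor:KL}
Every complete Dedekind-like ring is tame, whether or not its residue field extension is separable. Its indecomposable finitely generated modules are classified by Corollary~\ref{cor:Modules}, and their ranks at the minimal primes sum to at most two.
\end{cor}
\begin{proof}
By Example~\ref{ex:Dedekind}, only the last claim needs proof. The sum of the ranks of a module is the number of stalks in degree $0$ in $X\otimes_\Lambda\Gamma$, where $X$ is its minimal presentation. The letter of a stalk is free, so it occurs only at a free end of a string. If both ends are free, then each $U_w$ is one-dimensional. If only one end is free, then each $U_w$ has dimension at most two.
\end{proof}

Klingler and Levy \cite{KL1} show that a complete local commutative ring is finite-length wild unless it is a quotient of a Dedekind-like ring or one of the artinian rings that they call Klein rings. The modules in the last two cases are classified in \cite{KL2}, apart from the inseparable case. Corollary~\ref{cor:KL} removes this exception.

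% =================================================
\section{Algebras That Are Not Nodal}\label{sec:Wild}
% =================================================
Let $\Lambda$ be a non-zero algebra with no non-zero ideal of finite length, and put $J=\rad\Lambda$. We may replace $R$ by its image in $\Lambda$. Until Section~\ref{sec:MainProof}, we assume that $R$ has dimension one. Choose $\pi\in\m$ that is not a zero-divisor on $\Lambda$. Then $A=\Lambda[\pi^{-1}]$ is artinian.

\subsection{Flagged lattices}
A \emph{lattice} is a finitely generated $\Lambda$-module $L$ on which $\pi$ acts injectively. We write $L_\pi=L[\pi^{-1}]$, and call $L$ a lattice \emph{in} $L_\pi$.

\begin{defn}
A \emph{flag} on a lattice $L$ is a chain of $A$-submodules $0=F_0\subset\cdots\subset F_r=L_\pi$ whose factors are indecomposable projective $A$-modules. We call these factors the \emph{pieces} of the flagged lattice.
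\end{defn}

An idempotent endomorphism of $L$ that preserves the flag acts on each piece as $0$ or $1$. So every flagged lattice is a direct sum of indecomposable flagged lattices, and the pieces are distributed among the summands. An indecomposable flagged lattice has a local endomorphism ring.

\subsection{Three pieces give wildness}
\begin{prop}\label{prop:Three}
Suppose that some indecomposable flagged lattice $P$ is projective as a $\Lambda$-module and has at least three pieces. Then $\Lambda$ is wild and is not tame.
\end{prop}
\begin{proof}
Choose a splitting $P_\pi=U_1\oplus\cdots\oplus U_r$ of the flag, and put $L_c=P\cap U_c$. We call $1,\ldots,r$ \emph{colours}. Let $B$ be the endomorphism ring of the flagged lattice $P$, and let $\ol B=B/\rad B$.

The ring $\End_A(U_c)$ is local, and its residue division ring has a valuation ring as in \ref{R:Orders}. Let $\mathcal O_c\subseteq\End_A(U_c)$ be the preimage of this valuation ring, and let $\chi_c\colon\mathcal O_c\to k_c$ be the map onto the residue division ring of the valuation. The action of $B$ on the $c$-th piece lands in $\mathcal O_c$, since $B$ is finite over $R$. It induces an embedding $\iota_c\colon\ol B\to k_c$, since a power of $\rad B$ lies in $\pi B$.

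\emph{Step 1: a graph.} Join a black vertex $u$ to a white vertex $u'$ by three paths whose vertices are alternately black and white. Colour their edges, starting from $u$, by
\[
	(1,2,3),\qquad(3,2,1),\qquad(2,1,2,3,2).
\]
We call this graph the \emph{core}. At each white vertex, attach an edge of each missing colour that leads to a new black vertex. Then, at each black vertex, attach an edge of each missing colour that leads to a new white vertex. Assign the lattice $L_c$ to each of these last white vertices, where $c$ is the colour of its edge. Assign $P$ to all other vertices. Each vertex that carries $P$ meets exactly one edge of each colour. Let $c(e)$ be the colour of the edge $e$.

Write $e\prec e'$ if the edges $e$ and $e'$ share a black vertex and $c(e)<c(e')$, or if they share a white vertex and $c(e)>c(e')$. This relation has no cycles. Indeed, a shortest cycle would be a closed walk without backtracking, along which the colours alternately rise and fall. Such a walk stays in the core and traverses one of the three paths. But each path has three consecutive colours in monotone order. So we can extend $\prec$ to a total order on the edges.

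\emph{Step 2: the modules.} For each pair of colours, choose a finitely generated $R$-submodule $Z_{c'c}\subseteq\Hom_A(U_c,U_{c'})$ that contains the $(c',c)$ entries of all homomorphisms between the lattices $P,L_1,\ldots,L_r$. The ring $B$ is the kernel of the map $\End_\Lambda(P)\to\bigoplus_{c'>c}Z_{c'c}$. By the Artin--Rees lemma, there is an integer $b\geq0$ such that, for all $N\geq b$,
\begin{equation}\label{eq:AR}
	\text{the preimage of }\bigoplus_{c'>c}\pi^NZ_{c'c}\text{ is contained in }B+\pi^{N-b}\End_\Lambda(P).
\end{equation}
Fix $N$ so large that $\pi^{N-b}Z_{cc}$ and $\pi^NZ_{cc'}Z_{c'c}$ lie in $\Ker\chi_c$ for all $c$ and $c'$.

Let $P_0$ be the direct sum of the lattices at the black vertices, and $L_0$ the direct sum of those at the white vertices. Both are lattices in $W=\bigoplus_eU_{c(e)}$, and $P_0$ is projective. Choose integers $a_e$ with $a_{e'}\geq a_e+N$ whenever $e\prec e'$ in the total order. Take them so large that $\pi^{a_e}$ times the $e$-th component of $L_0$ lies in $\pi^NP_0$. Let $g_e\in\FF$ be the two generators on the first edges of the second and third paths, and put $g_e=1$ on all other edges.

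Let $V$ be an $R\FF$-module that is the $\m$-adic completion of a free $R$-module. This includes the free modules of finite rank. With tensor products over $R$, put
\[
	\delta=\bigoplus_eg_e\otimes\pi^{a_e}\colon V\otimes W\to V\otimes W,\qquad M_V=(V\otimes P_0)/\delta(V\otimes L_0).
\]
Then $M_V=V\otimes_{R\FF}M$ for a fixed bimodule $M$. It is annihilated by a power $\pi^{n_0}$ that does not depend on $V$.

\emph{Step 3: the homomorphisms.} Let $V'$ be a second such module, and put $\ol V=V/\m V$ and $\cH=\Hom_R(V,V')$. The $R$-module $\cH$ is a product of copies of $V'$, and so it is flat. Moreover,
\[
	\cH/\m\cH=\Hom_K(\ol V,\ol{V'}),\qquad\Hom_\Lambda(V\otimes L,V'\otimes L')=\cH\otimes\Hom_\Lambda(L,L')
\]
for all lattices $L$ and $L'$. We will construct additive maps
\[
	\vartheta\colon\Hom_\Lambda(M_V,M_{V'})\to\Hom_{K\FF}(\ol V,\ol{V'})\otimes_K\ol B
\]
that respect composition, and that send the map induced by $\psi\in\Hom_{R\FF}(V,V')$ to $\ol\psi\otimes1$.

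A homomorphism $M_V\to M_{V'}$ lifts to some $f\in\cH\otimes\End_\Lambda(P_0)$, and then $h=\delta^{-1}f\delta$ lies in $\cH\otimes\End_\Lambda(L_0)$. The entries of $f$ and $h$ lie in the modules $\cH\otimes Z_{c'c}$, and they satisfy
\[
	h_{e'e}=\pi^{a_e-a_{e'}}g_{e'}^{-1}f_{e'e}g_e.
\]
Call an entry \emph{small} if it lies in $\cH\otimes\pi^NZ_{c'c}$. Then $f_{e'e}$ is small if $e\prec e'$, and $h_{e'e}$ is small if $e'\prec e$.

Consider the diagonal block of $f$ at a black vertex $v$ of the core, or the diagonal block of $h$ at a white vertex $v$ of the core. By the definition of $\prec$, its $(c',c)$ entries are small for $c'>c$. By \eqref{eq:AR} and the flatness of $\cH$, the block is congruent to an element of $\cH\otimes B$ modulo $\pi^{N-b}$. Let $x_v$ be the image of this element in $\Hom_K(\ol V,\ol{V'})\otimes_K\ol B$. If an edge $e$ of colour $c$ joins a black vertex $v$ to a white vertex $v'$ in the core, then the choice of $N$ gives
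\[
	\iota_c(x_v)=\chi_c(f_{ee}),\qquad\iota_c(x_{v'})=\chi_c(h_{ee}).
\]
Since $\iota_c$ is injective, these equations determine $x_v$ and $x_{v'}$, and they give $x_vg_e=g_ex_{v'}$. The first path shows that $x_u=x_{u'}$. The other two paths then show that $x_u$ commutes with both generators of $\FF$. We define the value of $\vartheta$ to be $x_u$.

Two lifts $f$ differ by a map with small entries, so $\vartheta$ is well defined. In the sum $(f'f)_{ee}=\sum_{e'}f'_{ee'}f_{e'e}$, every term with $e'\neq e$ has a small factor and is killed by $\chi_{c(e)}$. So $\vartheta$ respects composition. The formula for maps induced by $\psi$ is clear.

\emph{Step 4: conclusion.} Suppose that $V$ and $V'$ have finite rank and that $M_V\cong M_{V'}$. Then $\ol V\otimes_K\ol B\cong\ol{V'}\otimes_K\ol B$ as $K\FF$-modules. So $\ol V\cong\ol{V'}$ by the Krull--Schmidt theorem, and $\Lambda$ is wild.

Now let $S$ be the completion of the local ring $R[z]_{\m R[z]}$. It is flat and complete over $R$, and hence is the completion of a free module. For $n\geq1$, let $V_n$ be $S$ with the two generators of $\FF$ acting as $z$ and $z^n$. The module $M_n=M_{V_n}$ has length at most $d$ over $S$, where $d$ is the length of $P_0/\pi^{n_0}P_0$ over $R$. The map $\vartheta$ is zero on $\Hom_\Lambda(M_n,M_{n'})$ for $n\neq n'$. On $\End_\Lambda(M_n)$, it is a homomorphism to the division ring $K(z)\otimes_K\ol B$, and its image contains $K(z)$.

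Decompose $M_n$ as in \ref{R:Endo}. Exactly one of the projections onto the isotypic components is sent to $1$ by $\vartheta$. This component is a single indecomposable module $G_n$. Otherwise the projection would be a sum of two or more equivalent orthogonal idempotents, which is impossible in a division ring. The ring $\End_\Lambda(G_n)$ maps onto a ring containing $K(z)$, so $G_n$ has infinite length. If $G_n\cong G_{n'}$ with $n\neq n'$, then the projection onto $G_n$ factors through $M_{n'}$ and is killed by $\vartheta$, a contradiction. So the $G_n$ are pairwise non-isomorphic generic modules of endolength at most $d$, and $\Lambda$ is not tame.
\end{proof}

\subsection{Two pieces give a nodal algebra}
\begin{prop}\label{prop:Two}
Suppose that every indecomposable flagged lattice that is projective as a $\Lambda$-module has at most two pieces. Then $A$ is semisimple and $\Lambda$ is nodal.
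\end{prop}
\begin{proof}
\emph{Step 1: flagged lattices.} We claim the following.
\begin{enumerate}[label=(\roman*)]
	\item\label{it:Split} Every flagged lattice is a direct sum of projective flagged lattices with two pieces, and of lattices with one piece whose projective covers have at most two pieces.
	\item\label{it:Compare} Let $L$ and $L'$ be lattices with one piece that are not both projective, and let $\nu\colon L_\pi\to L'_\pi$ be a homomorphism. Then $\nu L\subseteq L'$, or $\nu$ is invertible and $L'\subseteq\nu L$.
\end{enumerate}

For \ref{it:Split}, let $P\to M$ be the projective cover of a flagged lattice, and let $N$ be its kernel. Then $N_\pi$ is projective over $A$. Give $P$ the flag that consists of a flag on $N$ followed by the preimage of the flag on $M$. Decompose $P$ into flagged summands $P_j$ with at most two pieces. Then $N=\bigoplus_j(N\cap P_j)$, and $M$ is the direct sum of the flagged lattices $P_j/(N\cap P_j)$. None of these is zero, because $N\subseteq PJ$. This proves \ref{it:Split}.

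For \ref{it:Compare}, give $L\oplus L'$ the flag whose middle term is the graph of $\nu$. By \ref{it:Split}, the intersection $M$ of this graph with $L\oplus L'$ is a direct summand. Since $\End_\Lambda(M)$ is local, one of the projections $M\to L$ and $M\to L'$ is a split monomorphism. It is an isomorphism, as $L$ and $L'$ are indecomposable. These two cases are the two alternatives.

\emph{Step 2: $A$ is semisimple.} Otherwise there is a non-zero map $\nu\colon U\to U'$ of indecomposable projective $A$-modules whose image $Y$ is a proper submodule. Let $M$ be a lattice in $U'$. For large $n$, neither of the lattices $\pi^{-1}M$ and $M+\pi^{-n}(M\cap Y)$ contains the other. So their sum $L'$ is not local. Since $L'$ is indecomposable, it is not projective. Let $L$ be any lattice in $U$. By \ref{it:Compare}, we have $\pi^{-j}\nu L\subseteq L'$ for all $j$, which is absurd.

\emph{Step 3: regular lattices.} Let $U$ be a simple $A$-module. Call a lattice in $U$ \emph{regular} if it is comparable with every lattice in $U$. By \ref{it:Compare}, a lattice that is not regular is projective, and hence is local. Regular lattices exist: if all lattices in $U$ are local, then any two of them are comparable. So the regular lattices form a non-empty chain $\mathcal C_U$, which is stable under the automorphisms of $U$.

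Let $L$ be regular. We claim that $LJ$ is the next member of $\mathcal C_U$. If $L$ is local, then every lattice contains $L$ or is contained in $LJ$, and the claim is clear. If not, then $L/LJ$ has length two by \ref{it:Split}. Each maximal sublattice $L_1$ of $L$ is then incomparable with another one, so it is not regular. Thus $L_1$ is local and $L_1J=LJ$. Every lattice therefore contains $L$, or is maximal in $L$, or is contained in $LJ$. This proves the claim.

Now let $L$ be any lattice in $U$, and let $L^+$ be the smallest regular lattice that contains it. If $L\neq L^+$, then $L\not\subseteq L^+J$, so $L$ is maximal in $L^+$ and $L^+$ is not local. In all cases, we obtain
\begin{equation}\label{eq:Plus}
	LJ=L^+J.
\end{equation}

Let $O$ be the valuation ring of $\End_A(U)$, let $x\in O^\times$ and let $L$ be regular. If $xL\subsetneq L$, then $x$ lies in the radical of $\End_\Lambda(L)$. A power of $x$ then lies in $\pi O$, which is impossible. The same holds for $x^{-1}$, so $xL=L$. The units generate $O$ additively, and hence $\mathcal C_U$ is a chain of $O$-lattices.

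Let $\Gamma\subseteq A$ be the stabiliser of all the chains $\mathcal C_U$. By \ref{R:Orders}, it is a hereditary serial order that contains $\Lambda$, and $L\rad\Gamma=LJ$ for every regular $L$. Since $\Gamma$ is a direct sum of regular lattices, we have $\rad\Gamma=\Gamma J$.

\emph{Step 4: the radicals agree.} It suffices to prove that $PJ=P\Gamma J$ for each indecomposable projective $\Lambda$-module $P$. By \ref{it:Split}, $P_\pi$ has length one or two. In the first case, $P\Gamma=P^+$ and we apply \eqref{eq:Plus}.

Suppose that $P_\pi$ has length two. The image of $P$ in a simple quotient of $P_\pi$ is not projective, because $P$ is indecomposable. So every such image is regular. Write $P\Gamma=N_1\oplus N_2$ with $N_1$ and $N_2$ regular. The image of $P$ in $N_j$ is a $\Gamma$-lattice that generates $N_j$, so it equals $N_j$. Hence $P\Gamma/P\Gamma J$ is the sum of two copies of $P/PJ$. Put $M=P+P\Gamma J$. Then $M/P\Gamma J$ is simple, and so $M\neq P\Gamma$.

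The lattice $M$ is indecomposable. Indeed, if $M=M_1\oplus M_2$, then the images of $P$ in $M_1$ and $M_2$ are $\Gamma$-lattices, which forces $P\Gamma\subseteq M$. By \ref{it:Split}, $M$ is therefore projective, and so it is local. Its maximal sublattice $P\Gamma J$ does not contain $P$, so $P=M$ and $PJ=P\Gamma J$.

We have shown that $J=\rad\Gamma$. Finally, a simple $\Gamma$-module has the form $S=L/LJ$ with $L$ regular. Let $P$ be the projective cover of $L$ over $\Lambda$. Then $S\otimes_\Lambda\Gamma=P\Gamma/P\Gamma J$. Its length over $\Gamma$ is the number of pieces of $P$, which is at most two by \ref{it:Split}. This is \ref{N3}.
\end{proof}

\subsection{The proof of the main theorem}\label{sec:MainProof}
\begin{thm}\label{thm:Main}
Let $\Lambda$ be a module-finite algebra over a complete local noetherian ring, and suppose that $\Lambda$ has no non-zero ideal of finite length. Then $\Lambda$ is tame if and only if it is nodal. If $\Lambda$ is not nodal, then it is wild.
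\end{thm}
\begin{proof}
A nodal algebra is tame by Theorem~\ref{thm:Tame}. Suppose that $\Lambda$ is not nodal, and assume as before that $R\subseteq\Lambda$. If $R$ has dimension one, then $\Lambda$ is wild and not tame by Propositions~\ref{prop:Two} and~\ref{prop:Three}.

If $R$ has dimension at least two, choose a prime $\p$ that is not minimal and has $\dim R/\p=1$. By Nakayama's lemma, $\p\Lambda_\p\neq\p^2\Lambda_\p$. So the artinian ring $A'=\Lambda_\p/\p^2\Lambda_\p$ is not semisimple. The image $\Lambda'$ of $\Lambda$ in $A'$ is one-dimensional and has no non-zero ideal of finite length. Moreover, $\Lambda'[\pi^{-1}]=A'$ for $\pi\in\m\setminus\p$. By the same two propositions, $\Lambda'$ is wild and not tame. As $\Lambda'$ is a quotient of $\Lambda$, the same holds for $\Lambda$.
\end{proof}

\appendix
% =================================================
\section{An Explicit Worked Example}\label{sec:Example}
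% =================================================
Let $\Lambda$ be the ring \eqref{eq:Exceptional}, and let $E=K(\rho)$ with $\rho^2=a$. Putting $y=\rho x$ identifies $\Lambda$ with the subring $K+xE[[x]]$ of $\Gamma=E[[x]]$. The ring $\Lambda\otimes_KE\cong E[[x,z]]/(z^2)$ has a non-semisimple ring of fractions, so it is wild by Propositions~\ref{prop:Two} and~\ref{prop:Three}. The ring $\Lambda$ itself is tame.

\subsection{The bunch}
We have $\Delta=E$ and $\Sigma=\End_K(E)$. So there is one index in each degree, and it is a crease. The algebra $\Sigma$ is generated over $E$ by the derivation $d/d\rho$, and the extension of bimodules $0\to E\to\Sigma\to\Theta\to0$ does not split.

For modules, we need only the degrees $0$ and $-1$. Their letters are $\hd_1<\hd_2<\cdots<\st^0$ and $\st^{-1}<\cdots<\tl_2<\tl_1$, respectively. The letters $\hd_l$ and $\tl_l$ are the ends of the complex $x^l\colon\Gamma\to\Gamma$. We draw an orbit by listing the letters $w(0)$. We write $-$ for the involution $r_1$, we write $\sim$ for the involution $r_0$, and we mark an end that is a crease by $\bullet$.

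\subsection{Strings}
Each string gives exactly one complex, since $\Sigma$ has only one simple module. The modules $\Lambda$, $K$ and $\Gamma$ correspond respectively to the strings
\[
	\bullet\,\st^0,\qquad\bullet\,\hd_1-\tl_1\sim\st^{-1},\qquad\st^0\sim\hd_1-\tl_1\sim\st^{-1}.
\]
For $l\neq m$, the string $\st^0\sim\hd_l-\tl_l\sim\tl_m-\hd_m\sim\st^0$ gives an indecomposable module of rank two. So the bound in Corollary~\ref{cor:KL} is attained.

\subsection{Symmetric bands}
The band $\bullet\,\hd_l-\tl_l\,\bullet$ has the ring $\Sigma\ast_E\Sigma$. Its modules are presented by the matrices $x^l(X+\rho Y)$, where $X$ and $Y$ are square matrices over $K$ and $X+\rho Y$ is invertible. They correspond to the regular Kronecker modules $(X,Y)$ over $K$ that avoid the closed point $z^2=a$ of the projective line. The Kronecker module $K[z]/(z^2-a)^n$ at that point gives a matrix of corank one over $E$. It corresponds to the string from $\st^0$ to $\st^{-1}$ that passes through the tie $\hd_l-\tl_l$ exactly $2n-1$ times.

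\subsection{Asymmetric bands}
The field $E$ has no non-trivial $K$-automorphisms. So every asymmetric band has the ring $E[T,T^{-1}]$. For $l<m$, consider the cycle $\hd_l-\tl_l\sim\tl_m-\hd_m\sim\hd_l$. Its modules are presented by the block matrices
\[
	\begin{pmatrix}\rho&1\\1&0\end{pmatrix}
	\begin{pmatrix}x^l\Phi&0\\0&x^m\end{pmatrix}
	\begin{pmatrix}1&\rho\\0&1\end{pmatrix}
	=\begin{pmatrix}\rho x^l\Phi&ax^l\Phi+x^m\\x^l\Phi&\rho x^l\Phi\end{pmatrix},
\]
where $\Phi$ runs through the indecomposable invertible matrices over $E$, up to similarity.

\end{document}
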